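# The regularity of an edge ideal is within a doubly logarithmic factor of the induced matching number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a graph with $n$ vertices and induced matching number $\nu\ge1$. We prove that, over every field,
$$\nu\le\operatorname{reg}S/I(G)\le 63\,\nu\log_2\log_2(2n/\nu).$$
For edge ideals with linear syzygies, this improves the $O(\log n)$ bound of Dao, Huneke and Schweig to $O(\log\log n)$. The same argument bounds the total Betti number of the independence complex by $(n/\nu)^{O(\nu)}$, which settles the main open problem of Adiprasito, Nevo and Tancer. In the other direction, we construct edge ideals with linear syzygies and regularity of order at least $\log\log\log n$.

## 1. Introduction

Graphs are finite and simple, $K$ is any field, and $\log=\log_2$. Let $I(G)\subseteq S=K[x_v:v\in V(G)]$ be the edge ideal of $G$, and put $\operatorname{reg}G=\operatorname{reg}S/I(G)$. Let $\nu(G)$ be the largest number of edges in an induced matching. A graph is *gap-free* if $\nu(G)\le1$. We write $\operatorname{Ind}G$ for the independence complex and $b(G)$ for the sum of its reduced Betti numbers.

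We say that $G$ *satisfies $N_p$* if its complement has no induced cycle of length $4,\dots,p+2$. By [EGHP], this says that the resolution of $S/I(G)$ is linear for $p$ steps. In particular, $N_2$ means that $G$ is gap-free, or equivalently that $I(G)$ has linear syzygies.

A basic problem is to say what makes $\operatorname{reg}G$ large. Asensio, García-Marco and Gimenez [AGG, Question 8.1] ask for a characterization of the graphs whose regularity exceeds a given value. An exact answer must depend on the field [Ka]. One cause of large regularity is always available, since $\operatorname{reg}G\ge\nu(G)$ [Ka]. We show that, up to a doubly logarithmic factor, it is the only cause.

### Previous results

* Dao, Huneke and Schweig [DHS] proved that $N_p$, for $p\ge2$, implies $\operatorname{reg}G\le\log_{(p+3)/2}\frac{n-1}{p}+2$.
* Constantinescu, Kahle and Varbaro [CKV1, CKV2] obtained a doubly logarithmic bound for such graphs under an extra hypothesis, such as that $\operatorname{Ind}G$ has top-dimensional homology or is Cohen–Macaulay.
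* For graphs of maximum degree $\Delta$, Bıyıkoğlu and Civan [BC] proved $\operatorname{reg}G\le\Delta\,\nu(G)$.
* Adiprasito, Nevo and Tancer [ANT] proved $b(G)\le n^{O(\log n)}$ for gap-free graphs. Their main open problem is equivalent to asking whether $b(G)$ is polynomially bounded when $\nu(G)$ is bounded. They left it open even for $\nu=1$.
* Graphs satisfying $N_p$ can have any regularity $r$, by work of Januszkiewicz and Świątkowski [JS1, JS2] and of Osajda [Os]; see [CKV1, CKV2]. The explicit bound on their size in [CKV2, §7] is a tower of exponentials whose height grows with $r$.

### New results

**Theorem A.** *Let $G$ have $n$ vertices, maximum degree $\Delta$ and induced matching number $\nu\ge1$. Then*
$$\operatorname{reg}G\le63\,\nu\log\log(2n/\nu)\qquad\text{and}\qquad\operatorname{reg}G\le63\,\nu\log\log(4\Delta^2).$$

Let $J(G)=\bigcap_{uv\in E(G)}(x_u,x_v)$ be the cover ideal, which is the Alexander dual of $I(G)$.

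**Theorem B.** *There is an absolute constant $C$ such that every graph with $n$ vertices and induced matching number $\nu\ge1$ satisfies*
$$b(G)\le(Cn/\nu)^{100\nu}\qquad\text{and}\qquad\sum_i\beta_i(J(G))\le(Cn/\nu)^{105\nu}.$$

The exponents are optimal up to a constant factor, since a disjoint union of $\nu$ equal cliques has $b(G)=(n/\nu-1)^\nu$.

**Theorem C.** *For all $p\ge2$ and $r\ge1$, there is a graph satisfying $N_p$ that has regularity $r$ over every field and at most $2^{2^{(2p+4)^r}}$ vertices.*

Regularity and $\nu$ are additive over disjoint unions. Taking $\nu$ copies of the graph with $p=2$, we find that for every $\nu\ge1$ and all large $\lambda$,
$$\tfrac13\log\log\log\lambda-1\ \le\ \max\Big\{\frac{\operatorname{reg}G}{\nu}:\ \nu(G)=\nu,\ |V(G)|\le\lambda\nu\Big\}\ \le\ 63\log\log(2\lambda).$$
We do not determine the exact order of this maximum: a gap of one logarithm remains.

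Our last theorem shows that the gain for large $p$ in [DHS] persists at the doubly logarithmic scale, even when $n$ is replaced by the clique number.

**Theorem D.** *If $G$ satisfies $N_p$ with $p\ge3$ and has clique number $\omega\ge2$, then*
$$\operatorname{reg}G\le\frac{3\log\log\omega}{\log\lfloor(p+1)/2\rfloor}+3.$$

### Consequences

1. **Flag complexes with a forbidden induced subgraph.** Let $b_H(n)$ be the largest total Betti number of the clique complex of a graph with at most $n$ vertices and no induced copy of $H$. By [ANT, Theorem 1.2], $b_H(n)$ grows exponentially unless $H=K_{2,\dots,2,1,\dots,1}$. The question in [ANT] is whether it grows polynomially in this remaining case. Suppose such an $H$ has $m\ge2$ parts. Then the complement of a graph with no induced $H$ has $\nu\le m-1$, so Theorem B gives $b_H(n)=O_m(n^{100(m-1)})$. Thus *for every $H$, the function $b_H$ is either exponential or polynomially bounded.*

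2. **Coxeter groups.** Let $W$ be a right-angled Coxeter group on $n\ge2$ generators, and let $G$ be the graph of non-commuting pairs of generators. By [CKV2], $\operatorname{vcd}W$ is the maximum of $\operatorname{reg}G$ over all fields. An induced matching with $\nu$ edges gives a subgroup $\mathbb Z^\nu$. Hence *if $W$ contains no $\mathbb Z^{t+1}$, then $\operatorname{vcd}W\le63\,t\log\log(2n)$.* In particular, the least number of generators of a hyperbolic right-angled Coxeter group with $\operatorname{vcd}W=r$ is at least doubly and at most triply exponential in $r$.

3. **Powers.** The recent preprint [Du], on the Nevo–Peeva conjecture, shows that for gap-free $G$ the power $I(G)^q$ has a linear resolution exactly when $q\ge\operatorname{reg}G$. Combined with Theorem A, it gives linear resolutions for all $q\ge63\log\log(2n)$.

### Method

When $\nu$ is bounded, only polynomially many faces of $\operatorname{Ind}G$ have a link with nonzero homology (§2). A small set of vertices therefore meets all the large faces of this kind. Counting the remaining ones gives a potential that guides the deletion–link recursion. After $O(\nu)$ link steps, the ratio $n/\nu$ has dropped to $(n/\nu)^{4/5}$ (§3). Theorems A and B follow by iteration (§4). Theorems C and D are proved in §5 and §6. We have not optimized the constants.

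## 2. Few links carry homology

For a set $x$ of vertices, $N(x)$ is the set of vertices with a neighbour in $x$, and $N[x]=x\cup N(x)$. We abbreviate $x\cup\{v\}$ and $x\setminus\{v\}$ to $x+v$ and $x-v$. If $x$ is independent, its link in $\operatorname{Ind}G$ is $\operatorname{Ind}(G-N[x])$. Put
$$h_j(G)=\dim_K\widetilde H_{j-1}(\operatorname{Ind}G;K),\qquad\text{so that}\qquad b(G)=\sum_{j\ge0}h_j(G).$$
The graph with no vertices has $h_0=b=1$. A graph with an isolated vertex has $b=0$, because its independence complex is a cone. Hochster's formula [MS, Corollary 5.12] gives
$$\operatorname{reg}G=\max\{j:h_j(G[U])\ne0\text{ for some }U\subseteq V(G)\}.$$
For every vertex $v$, the long exact sequence of deletion and link gives
$$h_j(G)\le h_j(G-v)+h_{j-1}(G-N[v]),\tag{1}$$
$$h_j(G-v)\le h_j(G)+h_j(G-N[v]).\tag{2}$$

Call $G$ *$r$-minimal* if $h_r(G)\neq0$ and $h_r$ vanishes on every proper induced subgraph. A graph of regularity $r$ has an $r$-minimal induced subgraph. By (1),
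$$G\text{ is $r$-minimal}\ \Longrightarrow\ h_{r-1}(G-N[v])\ne0\text{ for every vertex }v.\tag{3}$$

Let $M(G)$ be the number of maximal independent sets of $G$. It does not increase on passing to an induced subgraph. Bounds of the following kind are classical [BY, FHT]; we include a proof.

**Lemma 2.1.** *$M(G)$ is at most the number of induced matchings of $G$, including the empty one.*

*Proof.* Both numbers are $1$ if $G$ has no vertices. Otherwise fix a vertex $v$. The map $Z\mapsto Z-v$ is injective on the maximal independent sets $Z$ of $G$. Suppose $Z-v$ is not maximal in $G-v$. Then $v\in Z$, and some $u\in N(v)$ has no neighbour in $Z-v$. In that case $Z-v$ is a maximal independent set of $G-N[\{u,v\}]$. Therefore
$$M(G)\le M(G-v)+\sum_{u\in N(v)}M(G-N[\{u,v\}]).$$
The number of induced matchings satisfies the same recursion with equality. ∎

**Lemma 2.2.** $2^{\operatorname{reg}G}\le M(G)$.

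*Proof.* We show by induction on $r$ that $h_r(G)\ne0$ implies $M(G)\ge2^r$. This is clear for $r=0$. For $r\ge1$ we may assume that $G$ is $r$-minimal, and then $G$ has an edge $uv$. No independent set contains both $u$ and $v$. So (3) gives $M(G)\ge M(G-N[u])+M(G-N[v])\ge2^r$. ∎

For a nonempty independent set $Z$, put
$$\operatorname{St}(Z)=\bigcup_{v\in Z}\operatorname{Ind}(G-N(v)).$$
This is the *star cluster* of Barmak [Ba]. It contains every independent set that meets $Z$. For nonempty $Y\subseteq Z$, the intersection of the terms indexed by $Y$ is $\operatorname{Ind}(G-N(Y))$, which is a cone with apex any vertex of $Y$. By the nerve theorem, $\operatorname{St}(Z)$ is contractible.

Call an independent set $y$ *active* if $b(G-N[y])\ne0$.

**Lemma 2.3.** *Every active set is the intersection of two maximal independent sets, possibly equal. Hence there are at most $M(G)^2$ active sets.*

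*Proof.* Let $y$ be active and $G'=G-N[y]$. If $G'$ has no vertices, then $y$ is itself maximal. Otherwise let $Z$ be a maximal independent set of $G'$. If every maximal independent set of $G'$ met $Z$, then $\operatorname{Ind}G'$ would equal the star cluster of $Z$ in $G'$, which is contractible. So some maximal independent set $Z'$ of $G'$ is disjoint from $Z$. Now $y\cup Z$ and $y\cup Z'$ are maximal independent sets of $G$ with intersection $y$. ∎

The active sets of $G$ also control the links in its induced subgraphs. For an independent set $x$ and a vertex set $U$ disjoint from $x$, put
$$G(x,U)=G[U\setminus N[x]].$$

**Lemma 2.4.** *If $b(G(x,U))\ne0$, then $G$ has an active set $y$ with $x\subseteq y$ and $y\cap U=\emptyset$.*

*Proof.* We use induction on the number of vertices outside $x\cup U$. If there are none, then $G(x,U)=G-N[x]$ and we take $y=x$.

Otherwise choose $v\notin x\cup U$. If $v\in N(x)$, then $G(x,U+v)=G(x,U)$, and we apply induction to $(x,U+v)$. If $v\notin N(x)$, put $G'=G(x,U+v)$. Then $G'-v=G(x,U)$ and $G'-N[v]=G(x+v,U)$. By (2), one of $G(x,U+v)$ and $G(x+v,U)$ has $b\ne0$. Apply induction to that pair. ∎

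For an integer $\nu\ge1$ and a real number $\lambda\ge4$, let $\mathcal G(\nu,\lambda)$ be the class of graphs with induced matching number at most $\nu$ and with at most $\nu\lambda$ vertices. This class is closed under taking induced subgraphs.

If $n\le\nu\lambda$ and $c$ is an integer with $1\le c\le\lambda$, then
$$\sum_{i\le c\nu}\binom ni\le(\lambda/c)^{c\nu}(1+c/\lambda)^n\le(e\lambda/c)^{c\nu}.\tag{4}$$
An induced matching is determined by its vertex set. So Lemma 2.1 and (4) with $c=2$ show that every $G\in\mathcal G(\nu,\lambda)$ satisfies
$$M(G)^2\le(e\lambda/2)^{4\nu}\le\lambda^{5\nu},\tag{5}$$
where the last step uses $(e/2)^4<4\le\lambda$.

## 3. The reduction theorem

**Theorem 3.1.** *Let $\lambda\ge2^{32}$ and $G\in\mathcal G(\nu,\lambda)$. There are induced subgraphs $G_1,\dots,G_m\in\mathcal G(\nu,\lambda^{4/5})$ and integers $0\le d_i\le20\nu$, with $0\le m\le\lambda^{20\nu}$, such that*
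$$h_j(G)\le\sum_{i=1}^m h_{j-d_i}(G_i)\qquad\text{for all }j.$$

*Proof.* Put
$$A=\lambda^{5\nu},\qquad s=\nu\lambda^{1/2},\qquad\theta=\lambda^{-1/4}.$$
By Lemma 2.3 and (5), $G$ has at most $A$ active sets.

**Step 1: a small set meeting all large active sets.** Call an active set *large* if it has more than $s$ vertices. A large set contains more than a fraction $\lambda^{-1/2}$ of all vertices. By averaging, in any nonempty family of large sets some vertex lies in at least a fraction $\lambda^{-1/2}$ of the members.

Choose such a vertex for the family of large active sets not yet met, and repeat. After $t\ge1$ choices, fewer than $Ae^{-t/\sqrt\lambda}$ sets remain. So there is a set $R$ that meets every large active set and satisfies
$$|R|\le\lceil\lambda^{1/2}\ln A\rceil\le6\nu\lambda^{1/2}\ln\lambda.$$

**Step 2: a potential.** Let $\mathcal F$ be the family of active sets disjoint from $R$. Each of its members has at most $s$ vertices. For a vertex set $x$, define
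$$w(x)=|\{y\in\mathcal F:x\subseteq y\}|,\qquad D(x)=\{v\notin x:\ w(x+v)>\theta\,w(x)\}.$$
Double counting gives $\sum_{v\notin x}w(x+v)\le s\,w(x)$. Hence, if $w(x)>0$, then $|D(x)|\le s/\theta=\nu\lambda^{3/4}$, and
$$|R\cup D(x)|\le\nu\lambda^{4/5}\big(6\lambda^{-3/10}\ln\lambda+\lambda^{-1/20}\big)\le\nu\lambda^{4/5}.\tag{6}$$
Indeed, the expression in parentheses is decreasing for $\lambda\ge2^{32}$ and is less than $0.6$ at $\lambda=2^{32}$.

**Step 3: branching.** A *state* is a pair $(x,U)$ of disjoint vertex sets such that
$$x\text{ is independent},\qquad R\subseteq U,\qquad w(x)\le A\theta^{|x|}.$$
Start with the state $(\emptyset,V(G))$, whose graph $G(x,U)$ is $G$. Treat each state by the first of the following rules that applies.

1. If $w(x)=0$, discard the state. In this case $b(G(x,U))=0$. Otherwise Lemma 2.4 would give an active set containing $x$ and disjoint from $U\supseteq R$, and this set would be counted by $w(x)$.

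2. If $U\setminus N[x]\subseteq R\cup D(x)$, declare the state *terminal*.

3. Otherwise choose $v\in U\setminus(N[x]\cup R\cup D(x))$, and replace the state by
$$(x,U-v)\qquad\text{and}\qquad(x+v,U-v).$$
Both are states, because $v\notin N[x]$, $v\notin R$ and $w(x+v)\le\theta w(x)$. Their graphs are $G(x,U)-v$ and $G(x,U)-N[v]$.

The process stops, since $U$ shrinks at each split. Applying (1) at every split gives
$$h_j(G)\le\sum_{(x,U)\text{ terminal}}h_{j-|x|}(G(x,U)).$$

By (6), the graph of a terminal state lies in $\mathcal G(\nu,\lambda^{4/5})$. A terminal state also satisfies $1\le w(x)\le\lambda^{5\nu-|x|/4}$, so $|x|\le20\nu$.

Finally, different terminal states have different sets $x$. If their branches separate at a split on $v$, then $v$ belongs to $x$ on one branch and can never be added to $x$ on the other. By (4) with $c=20$, there are at most $\lambda^{20\nu}$ terminal states. ∎

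## 4. Proofs of Theorems A and B

**Proof of Theorem A.** Fix $\nu$, and let $\rho(\lambda)$ be the largest $j$ such that $h_j(G)\ne0$ for some $G\in\mathcal G(\nu,\lambda)$. The class is closed under induced subgraphs, so $\rho(\lambda)$ is the largest regularity in it. We claim that
$$\rho(\lambda)\le63\,\nu\log\log\lambda\qquad\text{for all }\lambda\ge4.$$

For $4\le\lambda\le2^{32}$, Lemma 2.2 and (5) give
$$\rho(\lambda)\le\tfrac52\nu\log\lambda\le16\,\nu\log\log\lambda,$$
because $L/\log L\le32/5$ for $2\le L\le32$.

For $\lambda>2^{32}$ we use induction on $\lceil\lambda\rceil$. Theorem 3.1 gives
$$\rho(\lambda)\le20\nu+\rho(\lambda^{4/5})\le20\nu+63\nu\big(\log\log\lambda-\log\tfrac54\big).$$
Since $63\log\frac54>20$, the claim follows. Taking $\lambda=2n/\nu\ge4$ proves the first inequality of Theorem A.

For the second, delete all isolated vertices, which changes neither $\operatorname{reg}G$ nor $\nu$. Let $Z$ be the vertex set of a maximum induced matching. Then $G-N[Z]$ has no edges, so each of its vertices has a neighbour in $N[Z]\setminus Z$. Consequently
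$$n\le2\nu\big(1+(\Delta-1)+(\Delta-1)^2\big)\le2\nu\Delta^2,$$
and the first inequality applies. ∎

**Proof of Theorem B.** Fix $\nu$, let $B(\lambda)$ be the maximum of $b(G)$ over $\mathcal G(\nu,\lambda)$, and put $c_0=2^{2^{32}}$. We claim that $B(\lambda)\le c_0^\nu\lambda^{100\nu}$.

For $\lambda\le2^{32}$, counting faces gives $B(\lambda)\le2^{\nu\lambda}\le c_0^\nu$. For larger $\lambda$, Theorem 3.1 and induction give
$$B(\lambda)\le\lambda^{20\nu}B(\lambda^{4/5})\le\lambda^{20\nu}c_0^\nu\lambda^{80\nu}.$$
This proves the claim.

By the dual form of Hochster's formula [MS, Corollary 1.40],
$$\sum_i\beta_i(J(G))=\sum_{y\in\operatorname{Ind}G}b(G-N[y]).$$
For $G\in\mathcal G(\nu,\lambda)$, at most $\lambda^{5\nu}$ terms on the right are nonzero, by Lemma 2.3 and (5). Each term is at most $B(\lambda)$. Taking $\lambda=2n/\nu$ proves both inequalities. ∎

## 5. Proof of Theorem C

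Put $k=p+2$. We construct a finite group generated by $r$ involutions whose coset graph has no induced cycle of length $4,\dots,k$.

Coset complexes of groups with retractions were used in [JS1, JS2], and the recursive chains below are modelled on Otto's amalgamation chains [Ot]. To keep the group small, we define it by counting embeddings of trees into words modulo $2$. These counts generalize the coefficients of the Magnus expansion and are related to the graph coalgebras of [SW].

### 5.1 Admissible trees

We consider trees whose vertices carry labels from $[r]=\{1,\dots,r\}$. The *support* of a tree is the set of labels that occur in it. *Admissible* trees are defined recursively.

* A single labelled vertex is admissible.
* Let $T_1,\dots,T_m$ be disjoint admissible trees, with $2\le m\le k$. For each $j<m$, join a vertex $\beta_j\in T_j$ to a vertex $\alpha_{j+1}\in T_{j+1}$. The resulting tree is admissible provided that, for every $j<m$, the label of $\beta_j$ does not occur in $T_{j+1}$ and the label of $\alpha_{j+1}$ does not occur in $T_j$.

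**Lemma 5.1.** *Let $T$ be admissible, with support of size $t$. Then adjacent vertices of $T$ have different labels, $|V(T)|\le k^{t-1}$, and every subtree of $T$ is admissible.*

*Proof.* We use induction on the construction. The first statement is immediate. Each $T_j$ misses a label that occurs in a neighbouring piece, so its support is smaller than that of $T$. This gives the second statement. A subtree of $T$ meets a consecutive range of the $T_j$, each in a subtree, and contains the edges joining them. The conditions on labels are inherited, which gives the third statement. ∎

### 5.2 The group

Let $F=\langle s_1,\dots,s_r\mid s_1^2=\dots=s_r^2=1\rangle$. From now on, a *tree* is an admissible tree with an arbitrary orientation of its edges, and a *forest* is a disjoint union of trees.

A *placement* of a forest $T$ in a word $w=s_{a_1}\cdots s_{a_\ell}$ is a map $\varphi:V(T)\to\{1,\dots,\ell\}$, not necessarily injective, such that:

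* each vertex $u$ has label $a_{\varphi(u)}$;
* $\varphi(u)<\varphi(v)$ for each edge $u\to v$.

Let $\langle T,w\rangle\in\mathbb F_2$ be the number of placements modulo $2$. It is multiplicative over the components of $T$, and equals $1$ for the empty forest.

This value depends only on the element of $F$ that $w$ represents. To see this, insert $s_as_a$ into a word, and fix an ordering of $V(T)$. Given a placement that uses one of the two new positions, take the first vertex sent to either position and move it to the other. Its neighbours have labels different from $a$, so the result is again a placement. This is a fixed-point-free involution on the new placements.

Sorting the placements in a concatenation by the set $Y$ of vertices sent to the first word gives
$$\langle T,gh\rangle=\sum_Y\langle T[Y],g\rangle\,\langle T-Y,h\rangle,\tag{7}$$
where $Y$ runs over the vertex sets that no edge enters from outside.

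Write $g\equiv g'$ if $\langle T,g\rangle=\langle T,g'\rangle$ for every tree $T$. By (7) and Lemma 5.1, this equivalence relation is compatible with multiplication. Let $\Gamma=F/{\equiv}$ be the quotient group.

Every tree has at most $L=k^{r-1}$ vertices. There are at most $4^{\ell-1}2^{\ell-1}r^\ell$ isomorphism classes of oriented labelled trees on $\ell$ vertices, and hence at most $(8r)^L$ classes in all. Thus
$$|\Gamma|\le2^{(8r)^L}.\tag{8}$$

The one-vertex trees record the parity of each letter. So $\operatorname{sgn}(g)=(-1)^{\text{length of }g}$ is well defined on $\Gamma$.

Let $\pi_a$ be the endomorphism of $F$ that deletes the letter $s_a$. Then $\langle T,\pi_ag\rangle$ equals $0$ if the label $a$ occurs in $T$, and equals $\langle T,g\rangle$ otherwise. Hence $\pi_a$ descends to a retraction of $\Gamma$ onto the subgroup
$$\Gamma_a=\langle s_i:i\ne a\rangle.$$
These retractions commute.

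### 5.3 Trees detect double cosets

For $a,b\in[r]$, an *$(a,b)$-tree* is a tree with marked vertices $\alpha$ and $\beta$, labelled $a$ and $b$, such that the path between them is directed from $\alpha$ to $\beta$. When $a=b$ we allow $\alpha=\beta$.

**Lemma 5.2.** *If $g\in\Gamma\setminus\Gamma_a\Gamma_b$, then $\langle T,g\rangle=1$ for some $(a,b)$-tree $T$.*

*Proof.* Suppose that every $(a,b)$-tree vanishes on $g$. Put
$$g'=\pi_a(g)\,\big(\pi_a\pi_b(g)\big)^{-1}\,\pi_b(g)\in\Gamma_a\Gamma_b.$$
Then $\pi_ag'=\pi_ag$ and $\pi_bg'=\pi_bg$.

Every $(a,b)$-tree also vanishes on $g'$. Indeed, $g'$ is represented by a word $w'w''$ with no $s_a$ in $w'$ and no $s_b$ in $w''$. A placement would send $\alpha$ into $w''$ and $\beta$ into $w'$, whereas the directed path forces $\varphi(\alpha)\le\varphi(\beta)$.

We show by induction on $|V(T)|$ that $\delta(T)=\langle T,g\rangle-\langle T,g'\rangle$ is zero for every tree $T$. If $T$ misses the label $a$ or the label $b$, this follows by applying $\pi_a$ or $\pi_b$.

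Suppose $T$ has both labels. Let $T^*$ be obtained from $T$ by reversing an edge, and let $T',T''$ be the components left by deleting that edge. Its ends have different labels, so they never occupy the same position. Thus, for every $h\in\Gamma$,
$$\langle T,h\rangle+\langle T^*,h\rangle=\langle T',h\rangle\langle T'',h\rangle.$$
By induction the right side is the same for $h=g$ and $h=g'$, so $\delta(T)=\delta(T^*)$ in $\mathbb F_2$. Hence $\delta(T)$ does not depend on the orientation. Some orientation makes $T$ an $(a,b)$-tree, and so $\delta(T)=0$.

It follows that $g=g'\in\Gamma_a\Gamma_b$, a contradiction. ∎

**Lemma 5.3.** *Let $2\le m\le k$ and $i_0,\dots,i_{m+1}\in[r]$. If $g_j\in\Gamma_{i_j}\setminus\Gamma_{i_{j-1}}\Gamma_{i_{j+1}}$ for $1\le j\le m$, then $g_1\cdots g_m\ne1$.*

*Proof.* Represent $g_j$ by a word $w_j$ without the letter $s_{i_j}$. By Lemma 5.2 there is an $(i_{j-1},i_{j+1})$-tree $(T_j,\alpha_j,\beta_j)$ with $\langle T_j,g_j\rangle=1$. Choose one with the fewest vertices. It has a placement in $w_j$, so the label $i_j$ does not occur in it.

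Form $T$ from the disjoint union of the $T_j$ by adding the edges $\beta_j\to\alpha_{j+1}$ for $j<m$. The label $i_{j+1}$ of $\beta_j$ does not occur in $T_{j+1}$, and the label $i_j$ of $\alpha_{j+1}$ does not occur in $T_j$. So $T$ is admissible. We count its placements in $w=w_1\cdots w_m$, calling $w_j$ the $j$-th *block*.

Every placement satisfies
$$\varphi(\alpha_1)\le\varphi(\beta_1)<\varphi(\alpha_2)\le\dots<\varphi(\alpha_m)\le\varphi(\beta_m).$$
Because of its label, $\alpha_{j+1}$ cannot lie in block $j$. By induction from the left, $\alpha_j$ lies in block $j$ or later. Similarly $\beta_j$ cannot lie in block $j+1$, and by induction from the right, $\beta_j$ lies in block $j$ or earlier. Thus both $\alpha_j$ and $\beta_j$ lie in block $j$. Conversely, this condition implies the inequalities required by the new edges. Therefore
$$\langle T,w\rangle=\prod_{j=1}^m c_j \pmod 2,$$
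where $c_j$ is the number of placements of $T_j$ in $w$ with $\alpha_j$ and $\beta_j$ in block $j$.

Group the placements counted by $c_j$ according to the set $Z$ of vertices sent to block $j$ and the positions of all vertices outside $Z$. The set $Z$ contains the directed path from $\alpha_j$ to $\beta_j$. An inequality between a position inside the block and one outside does not depend on which inside position is used. So each nonempty group is in bijection with the placements of $T_j[Z]$ in $w_j$.

If $Z\ne V(T_j)$, the component of $T_j[Z]$ containing the marked path is a smaller $(i_{j-1},i_{j+1})$-tree. By the choice of $T_j$ it vanishes on $g_j$, so the group has even size. The group with $Z=V(T_j)$ has odd size. Hence each $c_j$ is odd, and
$$\langle T,g_1\cdots g_m\rangle=1\ne0=\langle T,1\rangle.\qquad∎$$

### 5.4 The graph

Let $H$ be the graph whose vertices of *type* $i\in[r]$ are the cosets $g\Gamma_i$. Two distinct vertices are adjacent when the cosets intersect, so adjacent vertices have different types. Let $G$ be the complement of $H$.

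*Size.* By (8), $G$ has $n\le r|\Gamma|\le2^{(16r)^L}$ vertices. Therefore
$$\log\log n\le k^{r-1}(4+\log r)\le(2k)^r=(2p+4)^r.$$

*Property $N_p$.* Suppose $v_1,\dots,v_m$ is an induced cycle of $H$ with $4\le m\le k$. Read indices modulo $m$, and let $i_j$ be the type of $v_j$. Choose $\gamma_j\in v_j\cap v_{j+1}$ and put $g_j=\gamma_{j-1}^{-1}\gamma_j\in\Gamma_{i_j}$. The cosets $v_{j-1}=\gamma_{j-1}\Gamma_{i_{j-1}}$ and $v_{j+1}=\gamma_j\Gamma_{i_{j+1}}$ are disjoint, so $g_j\notin\Gamma_{i_{j-1}}\Gamma_{i_{j+1}}$. But $g_1\cdots g_m=1$, which contradicts Lemma 5.3.

*Regularity.* The complex $\operatorname{Ind}G$ is the clique complex of the $r$-partite graph $H$. It has dimension $r-1$, so $\operatorname{reg}G\le r$. Consider the chain
$$z=\sum_{g\in\Gamma}\operatorname{sgn}(g)\,[g\Gamma_1,\dots,g\Gamma_r].$$
An element of $\bigcap_i\Gamma_i$ is fixed by the trivial homomorphism $\pi_1\cdots\pi_r$, so it equals $1$. The simplices in the sum are therefore distinct, and $z\ne0$ over every field.

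The simplices of $g$ and $gs_i$ share the face that omits type $i$, and their coefficients are opposite. Thus $\partial z=0$. A nonzero top-dimensional cycle is not a boundary, so $h_r(G)\ne0$ and $\operatorname{reg}G=r$. This proves Theorem C. ∎

## 6. Proof of Theorem D

**Lemma 6.1.** *Let $G$ be gap-free.*

*(a) If $Z$ is independent, then $\operatorname{reg}(G-Z)\ge\operatorname{reg}G-1$.*

*(b) If $h_r(G)\ne0$, then $\operatorname{reg}G[N(v)]\ge r-2$ for every vertex $v$.*

*Proof.* (a) Let $r=\operatorname{reg}G$. After passing to an induced subgraph and restricting $Z$ to it, we may assume that $h_r(G)\ne0$. We may also assume that $Z\ne\emptyset$. Then
$$\operatorname{Ind}G=\operatorname{Ind}(G-Z)\cup\operatorname{St}(Z).$$
The intersection of these two subcomplexes consists of the independent sets $x$ of $G-Z$ with $Z\not\subseteq N(x)$.

For an independent set $x$ of $G-Z$, the sets $N(u)\cap Z$ with $u\in x$ form a chain, since two incomparable ones would give an induced matching with two edges. So the intersection is $\operatorname{Ind}G[Y]$, where $Y=\{u\notin Z:Z\not\subseteq N(u)\}$. Since $\operatorname{St}(Z)$ is contractible, the Mayer–Vietoris sequence gives $h_r(G)\le h_r(G-Z)+h_{r-1}(G[Y])$. This proves (a).

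(b) Delete the neighbours of $v$ one at a time. At the end $v$ is isolated, so $h_r=0$. Applying (1) at a step where $h_r$ becomes zero, we find $u\in N(v)$ with $\operatorname{reg}(G-N[u])\ge r-1$. Since $G$ is gap-free, $Z=V(G)\setminus N[\{u,v\}]$ is independent. Deleting $Z$ from $G-N[u]$ leaves an induced subgraph of $G[N(v)]$. Now apply (a). ∎

Let $q=\lfloor(p+1)/2\rfloor\ge2$. Let $f(r)$ be the least clique number of a graph that satisfies $N_p$ and has regularity at least $r$. Then $f$ is nondecreasing and $f(1)=2$. We claim that
$$f(r)\ge f(r-3)^q\qquad(r\ge4).\tag{9}$$

Since $N_p$ passes to induced subgraphs and $f$ is nondecreasing, it suffices to find a clique of this size in every $r$-minimal graph $G$ satisfying $N_p$, for every $r\ge4$.

Let $v,u$ be distinct nonadjacent vertices of such a graph. By (3) and Lemma 6.1(b) applied to $G-N[u]$, the graph induced on $N(v)\setminus N[u]$ has regularity at least $r-3$. Choose in it a clique $Q(v,u)$ with $f(r-3)$ vertices.

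Fix distinct nonadjacent vertices $v_{-1},v_0$, which exist because $h_r(G)\ne0$. There are $f(r-3)^q$ sequences $(v_1,\dots,v_q)$ with
$$v_{i+1}\in Q(v_{i-1},v_i)\qquad(0\le i<q).$$
Take two of them, $(v_j)$ and $(v'_j)$, which first differ at index $i$. In the complement $H$ of $G$, the sequence
$$v_q,\dots,v_i,\ v_{i-1},\ v'_i,\dots,v'_q$$
is a walk with at least $3$ and at most $2q+1\le p+2$ terms. By construction, terms two steps apart are distinct and nonadjacent in $H$.

Suppose two nonconsecutive terms are equal or adjacent in $H$, and choose such a pair as close together along the walk as possible. They are at least three steps apart. They cannot be equal, since that would give a closer adjacent pair. So the segment between them is an induced cycle of $H$ of length between $4$ and $p+2$, contrary to $N_p$.

Hence $v_q$ and $v'_q$ are distinct and adjacent in $G$. The last terms of the sequences therefore form a clique of size $f(r-3)^q$, which proves (9).

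Iterating (9), a graph that satisfies $N_p$ and has regularity $r\ge1$ has
$$\omega\ge2^{\,q^{\lfloor(r-1)/3\rfloor}}.$$
Since $r\le3\lfloor(r-1)/3\rfloor+3$, Theorem D follows. ∎
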